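# Approximation Schemes for Expanding Search, Minimum Latency, and $k$-MST on Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A searcher starts at the root of a graph with edge lengths and vertex weights and minimizes the weighted sum of the times at which the vertices are reached. In *expanding search*, an edge costs time only once. In *pathwise search*, also known as minimum latency, it costs time on every traversal. On general graphs, neither problem has a polynomial-time approximation scheme (PTAS) unless $\mathsf P=\mathsf{NP}$.

We give a randomized PTAS for both problems on every class of graphs that excludes a fixed minor, for arbitrary lengths and weights. We do the same for $k$-MST, $k$-TSP and $k$-stroll, and for orienteering with polynomially bounded integer lengths. All results follow from one structure theorem: after adding an $\varepsilon$-fraction of its length, any connected subgraph has a decomposition of constant width whose regions come from a polynomial-size family chosen in advance.

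## 1 Introduction

After a flood or an earthquake, a repair crew has to reopen blocked roads so that residents are reached as early as possible on average. Clearing a road is slow, while driving along a cleared road takes almost no time. This is the *expanding search problem* [1, 4]. If every traversal takes the same time, one obtains the *pathwise search problem*, also called the minimum latency or traveling repairperson problem [7].

Griesbach, Hommelsheim, Klimm, and Schewior [19] gave a $(2\mathrm e+\varepsilon)$-approximation for expanding search and a PTAS for Euclidean instances. They also showed that general graphs admit no PTAS unless $\mathsf P=\mathsf{NP}$. This leaves open which networks do admit one. Road networks are not complete Euclidean graphs. They are closer to planar graphs with some bridges and tunnels, and excluding a minor is a standard way to generalize planarity.

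The question has a history in the pathwise setting. Approximation schemes for weighted planar graphs were announced twice and turned out to be incorrect, and Sitters [25] posed the problem as open, together with planar $k$-TSP. The related $k$-MST problem, on which the algorithms of [19] for general graphs are built, was a long-standing open case as well [10, 14].

### 1.1 Our Contribution

We answer the question for every proper minor-closed class. For fixed $h$ and $\varepsilon>0$, we give the following randomized polynomial-time algorithms on $K_h$-minor-free graphs:

- a $(1+\varepsilon)$-approximation for expanding search and for pathwise search (Theorem 5.1);
- a $(1+\varepsilon)$-approximation for $k$-MST, $k$-TSP and $k$-stroll, also with vertex weights and a quota (Theorem 6.1);
- a $(1-\varepsilon)$-approximation for orienteering that meets the budget exactly, if the lengths are positive integers given in unary (Theorem 6.2).

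The exponent of the running time depends on $h$ and $\varepsilon$. To our knowledge, no PTAS for any of these problems was known on minor-free graphs. For $k$-MST, the best scheme took quasi-polynomial time [14].

For planar graphs, Le [23] very recently obtained a stochastic embedding into treewidth $O(\log n/\varepsilon)$. As noted in [10], such an embedding gives a PTAS for planar $k$-MST, and it can be expected to cover the planar latency problems too. We claim no priority for these planar cases. Our proof uses no low-distortion embedding, and the exact-budget result appears to be new even for planar graphs.

The common difficulty is that the set of vertices to be visited is unknown. A dynamic program must therefore avoid counting a vertex twice, and it can do so only if its subproblems are confined to regions that it can enumerate. Our structure theorem (Theorem 3.3) provides such regions with a constant number of portals each. It rests on three ideas.

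1. We measure how much of a solution is *sparse* up to a given scale. This quantity is monotone in the scale. All modifications are charged to its changes, so the charges telescope and no factor $\log n$ is lost.
2. Where the solution is dense, we choose a scale at which few portals are crowded together. We then organize the subproblems along a tree decomposition of a minor of the graph.
3. Each subproblem uses the first suitable partition from a shared random list. This takes a constant number of bits per scale on average, so only polynomially many regions arise.

### 1.2 Further Related Work

Expanding search is $\mathsf{NP}$-hard [4] and polynomial-time solvable on trees [1]. Its first constant-factor approximation is due to Hermans et al. [20]. On general graphs, the classical guarantees are $3.59$ for pathwise search [11], $2$ for $k$-MST [18], and $2+\varepsilon$ for orienteering [12].

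For pathwise search on trees and in the Euclidean plane, Arora and Karakostas [3] gave a quasi-polynomial scheme and Sitters [25] a PTAS. Skachkov and Dorn [26] recently gave an efficient PTAS in fixed dimension. Orienteering has a PTAS in Euclidean space [13] and a quasi-polynomial scheme in doubling metrics of bounded aspect ratio [24].

When the vertices to be visited are given, light spanners yield approximation schemes, for example for planar Steiner tree [9] and minor-free subset TSP [22]. Minor-free metrics also embed into polylogarithmic treewidth with expected distortion $1+\varepsilon$ [15]; see [10] for a better bound on apex-minor-free graphs.

We borrow several ideas. Portals and patching are due to Arora [2], and shifting to Baker [5]. Bartal et al. [6] treat dense and sparse parts of a tour separately and let a dynamic program choose among random cuts. Separators made of contracted clusters appear in [15]. Section 5 is a version of the reduction of Sitters [25], which was adapted to expanding search in [19]. Our notion of excess and its use for orienteering follow Chen and Har-Peled [13].

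## 2 Preliminaries

An instance consists of a connected simple graph $G=(V,E)$, a root $r$, lengths $\ell_e\in\mathbb N$, and weights $w_v\in\mathbb N$. An *expanding search* is a sequence of edges in which every prefix forms a tree containing $r$. A *pathwise search* is a walk starting at $r$. A *search* is either of these.

The *latency* of a vertex is the length of the shortest prefix that reaches it. Let $W_\sigma(t)$ be the weight of the vertices of latency at most $t$ in the search $\sigma$. Both search problems ask to minimize the weighted sum of latencies,
$$L(\sigma)=\int_0^\infty \bigl(w(V)-W_\sigma(t)\bigr)\,dt .$$

Throughout, $h\ge4$ is fixed and all input graphs are $K_h$-minor-free. This property is preserved under deleting, contracting and subdividing edges.

In a graph with unit lengths, $d$ denotes distance and $B(v,t)$ the closed ball of radius $t$. The diameter of a vertex set is always measured in the whole graph. A partition *splits* a set if the set meets more than one part.

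We use two known tools. The first is a standard consequence of the decomposition of Klein, Plotkin, and Rao [21].

**Lemma 2.1.** *There are constants $\beta,\chi,\rho_0\ge1$, depending only on $h$, with the following property. For a connected $K_h$-minor-free graph with unit lengths and $\rho=2^j\ge\rho_0$, one can compute in time polynomial in $\rho$ and the size of the graph a list $\mathcal L_j$ of at most $\rho$ vertex partitions such that:*

1. *every part has diameter at most $\rho$;*
2. *in each partition, a set of diameter at most $\rho/\beta$ meets at most $\chi$ parts;*
3. *a uniformly random partition in $\mathcal L_j$ splits a set $U$ with probability at most $\beta\operatorname{diam}(U)/\rho$.*

*Proof.* Consider the following round with an integer parameter $W$. In each current component, run a breadth-first search, and delete all edges between layers $t$ and $t+1$ for all $t$ in one residue class modulo $W$. The theorem of [21] states that, after a number $h'$ of rounds depending only on $h$, every component has diameter $O_h(W)$ in the original graph, whichever classes are used.

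Choose $W=4b=\Theta_h(\rho)$ so that this diameter is at most $\rho$. Perform all $\chi=2^{h'}$ runs in which each round uses the class $0$ or the class $W/2$. In each round, one of the two choices leaves a given ball of radius $b$ intact. Hence the sets
$$U_a=\{v: B(v,b)\text{ lies in one component of run }a\}$$
cover all vertices.

For each integer $\theta\in[0,b/4]$, give $v$ the first color $a$ with $d(v,U_a)\le\theta$. Two vertices are in the same part if they have the same color $a$ and lie in the same component of run $a$. This gives (1).

Vertices of equal color at distance at most $b/2$ are in the same part, which gives (2). A set $U$ of diameter at most $b/2$ is split only if it receives two colors. Each function $d(\cdot,U_a)$ varies by at most $\operatorname{diam}(U)$ on $U$, so this happens for at most $\chi\operatorname{diam}(U)$ values of $\theta$. This gives (3) for $\beta\ge4\chi\rho/b$; for larger sets, (3) is trivial. ∎

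**Theorem 2.2** (DeVos et al. [17]; Demaine, Hajiaghayi, and Kawarabayashi [16]). *For every $\nu\ge2$, the vertices of a $K_h$-minor-free graph can be partitioned in polynomial time into $\nu$ classes such that deleting any one class leaves a graph of treewidth $O_h(\nu)$.*

For constant $\nu$, the corresponding tree decompositions can be computed in polynomial time [8].

## 3 The Structure Theorem

In this section, $G$ is a *$\lambda$-subdivision*: it arises from a connected simple $K_h$-minor-free graph by replacing every edge with a path of more than $\lambda$ unit edges. The original vertices are the *terminals*, and $N=|V(G)|$.

A *multigraph in $G$* consists of vertices of $G$ and copies of edges of $G$. Its number of edges is $|F|$, and $F+Y$ is the union with multiplicities added. The *$u$-excess* of $F$ is
$$\operatorname{ex}_u(F)=|F|-\max\sum_{a=1}^u d(x_a,y_a),$$
where the maximum is over pairs $x_a,y_a$ that are joined by $u$ edge-disjoint, possibly trivial, paths in $F$.

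A *located graph* is a multigraph in which each vertex is a copy of some vertex of $G$, its *location*. The length of an edge is the distance between the locations of its ends.

**Definition 3.1.** Let $\mathcal R$ be a family of subsets of $V(G)$. An *$(\mathcal R,\omega)$-layout* is a located graph with a rooted tree decomposition that satisfies the following conditions.

- Each bag has at most $\omega$ vertices, and each node has at most two children.
- Each node has a *region* in $\mathcal R$. The regions of its children are disjoint subsets of its own region.
- Each leaf may *claim* one vertex of its bag that is located at a terminal in its region.

Distinct leaves have disjoint regions, so no terminal is claimed twice.

**Definition 3.2.** Let $F$ be a multigraph in $G$, let $P\subseteq V(F)$, and let $S$ be a set of terminals in $F$. A layout *represents* $(F,P,S)$ if the following conditions hold.

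- Its edges are one copy of each edge of $F$, with the same locations, and further edges called *connectors*.
- A copy of each $v\in S$ is claimed, and each $v\in P$ has a designated copy in the root bag.
- For each $v\in V(F)$, all *principal copies* of $v$ are joined by paths of connectors. The principal copies are the claimed copy, the designated copy, and the ends at $v$ of the copied edges of $F$.

We show the following theorem.

**Theorem 3.3.** *Let $\eta\in(0,1]$ and $u\ge1$. There are constants $\lambda,\omega$ and a randomized polynomial-time algorithm that, given a $\lambda$-subdivision $G$, lists a family $\mathcal R$ with the following property. Fix a connected multigraph $F$ in $G$ with terminal set $S$, and a set $P\subseteq V(F)$ with $1\le|P|\le u$. With probability at least $1/2$, some $(\mathcal R,\omega)$-layout represents $(F,P,S)$ with connectors of total length at most $\eta\operatorname{ex}_u(F)$.*

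The algorithm does not know $F$. We construct the layout recursively, one range of scales at a time.

### 3.1 Sparse Edge Sets and the Potential

We fix the following constants in order.

- Let $M=\max\{6,2u\}$.
- Choose an integer $c$ with $2^c\ge28\beta$ and $2304\chi\beta\,2^{-c}\le\eta/12$.
- Choose an integer $\zeta$ with $128\chi\beta\,2^c/\zeta\le\eta/12$, and let $g=(c+6)\zeta$.
- Choose an integer $\nu$ with $288\chi^2\beta^2\,4^g/\nu\le\eta/12$.
- Let $m_0=128M2^c$ and $m=\max\{u,\;m_0+1,\;48\beta M4^g\}$.
- Choose $\tau$ with $m\bigl(3+\log_2(12\beta\tau)\bigr)\le\tau$, and let $\alpha=1/(12\beta\tau)$.
- Choose a multiple $i_0$ of $g$ with $2^{i_0-g}\ge\max\{\rho_0,2/\alpha\}$, and let $\lambda=2^{i_0}$.

A vertex set *contains* an edge if it contains both ends. A multiset of edges is *$l$-sparse* if, for every integer $0\le t\le l$, each ball of radius $2^t$ contains at most $M2^t$ of its edges. Let $s_l(F)$ be the largest size of an $l$-sparse submultiset of $F$. For $l<0$, we have $s_l(F)=|F|$.

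The function $s_l(F)$ is non-increasing in $l$. It is monotone and subadditive in $F$, because subsets of sparse sets are sparse. Define
$$S_l(F)=\sum_{t\ge0}2^{-t}s_{l-t}(F),\qquad \Phi_i(F)=\frac\eta4\bigl(4|F|-S_i(F)-S_{i-g}(F)\bigr).$$
The properties of $s_l$ give
$$0\le\Phi_i(F)\le\eta\bigl(|F|-s_i(F)\bigr),\qquad \Phi_i(F+Y)\le\Phi_i(F)+|Y|,\tag{1}$$
and, whenever the edges of $F$ are partitioned into $F_1,F_2,\dots$,
$$\sum_a\Phi_i(F_a)\le\Phi_i(F).\tag{2}$$

A path from $x$ to a vertex at distance at least $t$ contains, for each $0\le t'<t$, an edge whose ends have distances $t'$ and $t'+1$ from $x$. We call such a choice of $t$ edges a *ray* from $x$. A ball of radius $2^l$ contains at most $2\cdot2^l$ edges of a ray. Since $M\ge2u$, a union of $u$ rays is $l$-sparse for every $l$. Hence
$$\Phi_i(F)\le\eta\operatorname{ex}_u(F).\tag{3}$$

**Lemma 3.4.** *For $l\ge-1$, there is a family $\mathcal C_l$ of vertex sets such that every edge of $F$ is contained in one of them. Each set has diameter at most $6\cdot2^l$, and the diameters sum to at most $2s_l(F)$. For $l=-1$, the sets are the edges of $F$.*

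*Proof.* Let $F'$ be a largest $l$-sparse submultiset. Call a ball of radius $2^t\le2^l$ *tight* if it contains exactly $M2^t$ edges of $F'$. By maximality, every edge outside $F'$ lies in a tight ball.

Greedily select disjoint tight balls in order of non-increasing radius. Their radii sum to at most $|F'|/M$. After we triple their radii, they contain all tight balls. Take these enlarged balls and the edges of $F'$. The diameters sum to at most $6|F'|/M+|F'|\le2|F'|$. ∎

The next lemma shows that many well-separated points in a small area force a drop in $s_l$.

**Lemma 3.5.** *Let $\rho=2^j$ and $b=2^{j-c}\ge4$. Let $Q\subseteq V(F)$ have pairwise distances greater than $b$. Suppose that, for each $p\in Q$, the component of $F$ containing $p$ has a vertex at distance greater than $b$ from $p$. Call $p\in Q$ crowded if $|Q\cap B(p,5\rho)|>m_0$. Then the number of crowded vertices is at most*
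$$\frac8b\bigl(s_{j-c-2}(F)-s_{j+4}(F)\bigr).$$

*Proof.* Let $Z$ be a maximal set of crowded vertices with pairwise distances greater than $10\rho$. Let $Q'$ consist of the vertices of $Q$ within distance $10\rho$ of $Z$. Then $Q'$ contains all crowded vertices. The balls $B(z,5\rho)$ for $z\in Z$ are disjoint, so $|Q'|\ge m_0|Z|$.

Take a largest $(j+4)$-sparse submultiset and remove its edges in the balls $B(z,16\rho)$ for $z\in Z$. This removes at most $16M\rho|Z|\le b|Q'|/8$ edges. Then add a ray of $b/4$ edges of $F$ from each $p\in Q'$.

Distinct rays are more than $b/2$ apart. All rays lie within distance $11\rho$ of $Z$, whereas every retained edge has an end at distance more than $16\rho$ from $Z$. So a ball of radius at most $b/4$ contains either retained edges only or edges of a single ray only. The new multiset is therefore $(j-c-2)$-sparse, and its size is at least $s_{j+4}(F)+b|Q'|/8$. ∎

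### 3.2 Splitting a Piece

A *level* is a multiple $i\ge i_0$ of $g$. A *piece of level $i$* is a pair $(F,P)$, where $F$ is a multigraph in $G$ with $\operatorname{diam}V(F)\le2^i$, and $P\subseteq V(F)$ meets every component of $F$. The vertices in $P$ are its *portals*.

The *scales* of a level $i>i_0$ are the $\zeta$ integers $j$ for which the intervals $[j-c-2,\,j+4]$ tile $[i-2g,\,i-g]$. Different levels have different scales.

**Canonical trees.** The following objects do not depend on $F$. Fix a scale $j$ and partitions $\mathcal P,\mathcal P'\in\mathcal L_j$. Call the connected components of the parts of $\mathcal P'$ *clusters*. Contracting the clusters gives a $K_h$-minor-free graph $H$. Fix a vertex $z_y$ in each cluster $y$, called its *center*. Fix also a vertex $v_K$ in each part $K\in\mathcal P$, and call the cluster containing $v_K$ the *home* of $K$.

Let $A$ be one of the $\nu$ classes that Theorem 2.2 gives for $H$. Compute a tree decomposition of width $O_h(\nu)$ of $H$ without the edges incident to $A$. For each $K\in\mathcal P$, attach a new leaf whose bag is the home of $K$. Root the tree and make it binary by duplicating bags.

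We call the result a *canonical tree for $\mathcal P$*. For a node $x$, let $V_x$ be the union of the parts whose leaves are descendants of $x$, including $x$ itself.

**Frames.** Given a piece $(F,P)$ and a partition $\mathcal P$, assign each edge of $F$ to a part containing one of its ends. Let $F_K$ consist of $V(F)\cap K$ and the edges assigned to $K$, with their ends. Only parts that meet $V(F)$ are considered.

A *frame* for vertex sets $(P_K)_K$ is a located graph with a tree decomposition on a canonical tree for $\mathcal P$, with bags of size at most $\omega$, that satisfies two conditions.

- All bags contain one common copy of each vertex of $P$.
- The bag of leaf $K$ contains a distinguished copy of each $p\in P_K$. If $p\in P$, this is the common copy.

Here $\omega$ is a sufficiently large constant of order $\tau+m+m_0\cdot O_h(\nu)$.

**Lemma 3.6.** *Let $(F,P)$ be a piece of level $i>i_0$ with $|P|\le\tau$. There is a scale $j$ of level $i$ such that at least half of the partitions $\mathcal P\in\mathcal L_j$ are good, in the following sense. There are multigraphs $Y_K$ in $G$, sets $P_K$, and a frame of total edge length $\Lambda$ such that:*

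- **(a)** *$(F_K+Y_K,P_K)$ is a piece of level $i-g$, and $P\cap V(F_K)\subseteq P_K$.*
- **(b)** *$P_K\setminus P$ has at most $m$ vertices, each at distance at least $\alpha2^{i-2g}$ from $P$.*
- **(c)** *If $v$ lies in both $F_K$ and $F_{K'}$ with $K\ne K'$, then $Y_K$ connects $v$ to some $p\in P_K$ and $Y_{K'}$ connects $v$ to some $p'\in P_{K'}$ whose distinguished copies are equal or connected in the frame.*
- **(d)** *$2\sum_K|Y_K|+\Lambda\le\Phi_i(F)-\Phi_{i-g}(F)$.*

*Proof.* We omit the argument $F$. Put $\Delta=2^i$ and $D=S_{i-2g}-S_i$. The right-hand side of (d) equals $\eta D/4$. Since $F$ lies in a ball of radius $\Delta$, we have $s_i\le M\Delta$.

For $i-2g\le l\le i$, monotonicity and the identity $S_i=s_i+S_{i-1}/2$ give
$$s_l-s_i\le D,\qquad \sum_{t\ge0}2^{-t}(s_{l-t}-s_i)=(S_l-S_i)+(S_{i-1}-S_i)\le2D.\tag{4}$$
By averaging over the $\zeta$ scales, we can choose $j$ with
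$$s_{j-c-2}-s_{j+4}\le D/\zeta.\tag{5}$$
Put $\rho=2^j$ and $b=2^{j-c}$. Then $28b\le\rho/\beta$ and $16\rho\le2^{i-g}$, and $\Delta/\rho\le4^g$.

Call an integer $l\in[-1,j-c]$ *dense* if $s_l>2M\Delta$. The dense integers form an initial segment, and each satisfies $s_l\le2(s_l-s_i)$. If $j-c$ is dense, call the piece *heavy* and put $l^*=j-c$. Otherwise, call it *light* and let $l^*\ge-1$ be the smallest integer that is not dense.

**Patching.** Draw $\mathcal P\in\mathcal L_j$ uniformly. Let $X$ be the set of ends of the edges of $F$ that $\mathcal P$ splits. Every vertex shared by two graphs $F_K$ belongs to $X$. Let $n_l$ be the number of split sets in the family $\mathcal C_l$ of Lemma 3.4. By Lemma 2.1,
$$\mathbb E[n_l]\le2\beta s_l/\rho.\tag{6}$$

Put $X_{-1}=X$. For $0\le l\le l^*$, form $X_l$ by taking one vertex of $X$ from each set of $\mathcal C_l$ that contains a split edge of $F$. Then $|X_l|\le2n_l$ for $-1\le l\le l^*$, and every vertex of $X$ is within distance $6\cdot2^l$ of $X_l$. For $-1\le l<l^*$, join each vertex of $X_l$ to a nearest vertex of $X_{l+1}$ by a shortest path.

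We now define the set $Q$ of new portals. In the light case, let $Q=X_{l^*}$. In the heavy case, let $Q$ be a maximal subset of $X_{l^*}$ whose vertices are at distance greater than $b$ from each other and from $P$. In that case, join every other vertex of $X_{l^*}$ to $P\cup Q$ by a path of length at most $b$.

Following these paths takes each $x\in X$ to a vertex $\pi(x)\in P\cup Q$ in at most $13b$ steps. Discard the vertices of $Q$ that are not reached in this way. Let $Y_p$ be the union of the paths that lead to $p$.

A part $K$ *uses* $p$ if $\pi(x)=p$ for some $x\in X\cap V(F_K)$. Such a part meets $B(p,14b)$. By Lemma 2.1(2), at most $\chi$ parts use $p$. Let $Y_K$ initially be the sum of the graphs $Y_p$ over all $p$ that $K$ uses.

In both cases, $\sum_K|Y_K|\le24\chi\sum_{l\text{ dense}}2^ln_l$. By (6) and (4), the expectation of this bound is at most
$$96\chi\beta\sum_{l\le j-c}2^{l-j}(s_l-s_i)\le192\chi\beta\,2^{-c}D.$$
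By Markov's inequality and the choice of $c$, with probability at least $5/6$,
$$2\sum_K|Y_K|\le\eta D/12.\tag{7}$$

**First case: the piece is light.** By (6), $\mathbb E|Q|\le8\beta M4^g$. Hence $|Q|\le m$ with probability at least $5/6$.

The probability that some ball $B(p,\alpha\rho)$ with $p\in P$ is split is at most $2\beta\alpha\tau=1/6$. If none is split, all vertices of $X$ are at distance at least $\alpha\rho-1\ge\alpha2^{i-2g}$ from $P$.

These two events and (7) hold together with probability at least $1/2$. Let $P_K$ consist of $P\cap V(F_K)$ and the vertices that $K$ uses. As the frame, take any canonical tree for $\mathcal P$ with one copy of $P\cup Q$ in all bags and no edges. Then (b), (c) and (d) hold. We check (a) at the end.

**Second case: the piece is heavy.** Here $s_{j-c}\le2D$ by (4), so $\mathbb E|Q|\le8\beta D/\rho$. With probability at least $1/2$, both (7) and
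$$|Q|\le48\beta D/\rho\tag{8}$$
hold. Fix such a partition $\mathcal P$.

Every component of $F$ meets $P$, so Lemma 3.5 applies to $Q$. By (5), at most $8D/(b\zeta)$ vertices of $Q$ are crowded.

For each $p\in Q$ and each part $K$ using $p$, fix a shortest path from $p$ to $v_K$. It has length at most $2\rho$. Now draw $\mathcal P'\in\mathcal L_j$ and then the class $A$ uniformly at random. Let $U_p$ be the set of clusters met by the paths fixed for $p$. This set is connected in $H$ and contains the home of every part that uses $p$. An edge is split by $\mathcal P'$ with probability at most $\beta/\rho$, so
$$\mathbb E|U_p|\le1+2\chi\beta\le3\chi\beta.$$

Call $p$ *blocked* if $U_p$ meets $A$. This has probability at most $3\chi\beta/\nu$. Call $p$ *regular* if it is neither blocked nor crowded.

If $U_p$ and $U_{p'}$ share a cluster, then $d(p,p')\le5\rho$. Thus each cluster belongs to $U_p$ for at most $m_0$ regular vertices $p$. In particular, each part uses at most $m_0$ regular vertices.

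If a part $K$ uses irregular vertices of $Q$, choose one of them as its *anchor* $a_K$. Add to $Y_K$ a shortest path from each of the others to $a_K$. Each such path has length at most $2\rho$. Let $P_K$ consist of $P\cap V(F_K)$, the vertices of $P$ and the regular vertices that $K$ uses, and $a_K$ if it exists. Since $b\ge2^{i-2g}$, condition (b) holds.

We build the frame on the canonical tree given by $\mathcal P,\mathcal P'$ and $A$. It has the following vertices:

- one copy of each vertex of $P$, in all bags;
- one copy of each center $z_y$, at the nodes whose bag in the canonical tree contains $y$;
- one copy of each regular $p$, at the nodes whose bag in the canonical tree meets $U_p$;
- a private copy of $a_K$ at leaf $K$.

For regular $p$, the set $U_p$ is connected and avoids $A$, so its nodes form a subtree. This subtree includes the leaf of every part using $p$. Every bag has at most $\tau+1+(m_0+1)\,O_h(\nu)\le\omega$ vertices.

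Fix $p_0\in P$. The frame has the following edges.

- For each blocked $p$ and each part $K$ using it, join $a_K$ to $p_0$. This edge has length at most $\Delta$.
- For each crowded but unblocked $p$, join $a_K$ to the center of the home of $K$ for every part $K$ using $p$. Also join $z_y$ to $z_{y'}$ for each edge $yy'$ of a spanning tree of $H[U_p]$. Each of these edges has length at most $3\rho$.

Both ends of every edge lie in a common bag. The anchors of all parts that use the same irregular vertex are now connected, which proves (c).

It remains to bound the additions to the left-hand side of (d). A blocked vertex contributes at most $\chi(\Delta+4\rho)\le2\chi\Delta$. A crowded, unblocked vertex contributes at most $7\chi\rho+3\rho|U_p|$, and this expression has expectation at most $16\chi\beta\rho$. Whether a vertex is crowded does not depend on $\mathcal P'$ or $A$. By (8), the expected total is at most
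$$2\chi\Delta\cdot\frac{3\chi\beta}{\nu}\cdot\frac{48\beta D}{\rho}+16\chi\beta\rho\cdot\frac{8D}{b\zeta}\le\frac{\eta D}{12}+\frac{\eta D}{12}.$$
Fix $\mathcal P'$ and $A$ that achieve this bound. Together with (7), this proves (d).

**Condition (a).** In both cases, $F_K+Y_K$ lies within distance $2\rho$ of $K$. Its diameter is therefore at most $5\rho\le2^{i-g}$. A component of $F_K$ either is a component of $F$, and so meets $P$, or contains a vertex of $X$. Every vertex of $X\cap V(F_K)$, and every vertex of $Y_K$, is connected to $P_K$ in $Y_K$. Hence every component of $F_K+Y_K$ meets $P_K$. ∎

### 3.3 Proof of Theorem 3.3

Let $I$ be the smallest level with $2^I\ge N$. For every scale $j$ of a level in $(i_0,I]$, draw an infinite sequence of independent uniform partitions from $\mathcal L_j$. The algorithm will need only $O(\log N)$ terms of each sequence.

Start with the given pair $(F,P)$ as a piece of level $I$, and give it the *cell* $V(G)$. Split each piece of level $i>i_0$ by Lemma 3.6. In doing so, use the *first good partition* in the sequence for its scale, and resolve all other choices by a fixed rule. If the piece has cell $C$, its child for part $K$ has cell $C\cap K$. By induction, a piece with cell $C$ contains all terminals of $S\cap C$.

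**The number of portals.** To apply Lemma 3.6 throughout, we must show that $|P|\le\tau$ for every piece. A portal is *born at level $i'$* if it is created when a piece of level $i'$ is split. The initial portals are born at level $\infty$. By (b), a piece has at most $m$ portals of each birth level.

Suppose that a piece of level $i$ has a portal born at level $i'$ and another born at a higher level. Their distance is at most $2^i$ and, by (b), at least $\alpha2^{i'-2g}$. Hence
$$i<i'\le i+2g+\log_2(1/\alpha).$$
Including the highest one, at most $3+\log_2(1/\alpha)$ birth levels occur. The choice of $\tau$ gives the bound.

**The layout.** We show by induction that a piece $(F,P)$ of level $i$ with cell $C$ has a layout that represents $(F,P,S\cap C)$. Its regions are subsets of $C$, and its connectors have total length at most $\Phi_i(F)$.

At level $i_0$, the piece has diameter at most $\lambda$ and so contains at most one terminal. Apart from parallel edges, it is therefore a forest. Take a binary tree decomposition of this forest of width one, and add $P$ and the terminal to all bags. If $S\cap C\neq\emptyset$, let one leaf claim the terminal, and give the nodes on its path to the root the region $C$. All other regions are empty. No connectors are needed.

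At a higher level, take the frame and give its node $x$ the region $C\cap V_x$. Attach the layout of each child below its leaf, identifying the designated and distinguished copies of the child's portals. The connectors are the frame edges, the copies of the edges of the graphs $Y_K$, and the connectors of the children.

Every principal copy of a vertex $v$ is a principal copy in some child $K$ with $v\in V(F_K)$. Within one child, these copies are joined by connectors. A path in $Y_K$ lifts to a walk of connectors, because consecutive edges end in principal copies of the same vertex. So (c) joins the principal copies of $v$ in different children.

By induction, (1), (2) and (d), the connectors have total length at most
$$\Lambda+\sum_K\bigl(|Y_K|+\Phi_{i-g}(F_K+Y_K)\bigr)\le\Lambda+2\sum_K|Y_K|+\Phi_{i-g}(F)\le\Phi_i(F).$$
For the initial piece, this is at most $\eta\operatorname{ex}_u(F)$ by (3). Finally, if the cell of a piece is disjoint from $S$, we replace all regions in its layout by $\emptyset$.

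**The family of regions.** Let $q\le\log_2N+1$ be the number of levels in $(i_0,I]$. For $v\in S$, follow the pieces whose cells contain $v$. Let $t_1,\dots,t_q$ be the positions, in their sequences, of the partitions that these pieces use.

Each piece is determined by the sequences of higher levels. Conditioned on those, each term of its own sequence is good with probability at least $1/2$, independently. The conditional expectation of $2^{t_a/2}$ is thus at most $\sum_{t\ge1}2^{-t/2}<4$. For $J=4q+2\lceil\log_2(2N)\rceil$, Markov's inequality gives
$$\Pr[t_1+\dots+t_q>J]\le4^q2^{-J/2}\le\frac1{2N}.$$
With probability at least $1/2$, the sum is at most $J$ for all $v\in S$.

In this event, each cell that meets $S$ is determined by one of its vertices, one scale for each level above it, and a sequence of positive integers with sum at most $J$. There are at most $N\zeta^q2^J=N^{O(1)}$ such descriptions.

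The algorithm lists the cells $C$ given by all these descriptions. It outputs $\emptyset$, these cells, and all sets $C\cap V_x$, where $x$ ranges over the nodes of all canonical trees. There are polynomially many canonical trees, since $|\mathcal L_j|\le2^I=O(N)$. This completes the proof. ∎

## 4 The Segmented Case

We next consider searches that are evaluated at a constant number of deadlines. This is a version of the segmented problems in [19, 25].

**Theorem 4.1.** *Fix $h$, $\kappa$ and $\varepsilon\in(0,1]$. Given a $K_h$-minor-free instance, deadlines $0<t_1\le\dots\le t_\kappa$, and coefficients $\mu_j\ge0$, a randomized polynomial-time algorithm computes a search $\sigma$ of length at most $(1+\varepsilon)t_\kappa$ such that, with probability at least $1/2$,*
$$\sum_{j=1}^\kappa\mu_jW_\sigma(t_j+\varepsilon t_\kappa)\ \ge\ \max_{\sigma^*}\sum_{j=1}^\kappa\mu_jW_{\sigma^*}(t_j).$$
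*Here $\sigma^*$ ranges over searches of length at most $t_\kappa$ of the same kind, expanding or pathwise. In the pathwise case, a common end vertex within distance $t_\kappa$ of $r$ may be prescribed.*

We first optimize over all layouts at once. Consider a subdivision, integer bounds $B_1\le\dots\le B_\kappa$, and terminals $x_0=r,x_1,\dots,x_\kappa$. Consider a layout whose root bag has copies of these terminals, denoted by the same names.

A *schedule* in this layout consists of edge multisets $E_1,\dots,E_\kappa$ such that $E_1,\dots,E_j$ have total length at most $B_j$ for each $j$. It must also satisfy the following condition.

- In the expanding case, the graph $U_j$ formed by $x_0$ and $E_1\cup\dots\cup E_j$ is connected for each $j$.
- In the pathwise case, the graph $U_j$ formed by $x_{j-1}$, $x_j$ and $E_j$ is connected for each $j$. Its vertices of odd degree are $x_{j-1}$ and $x_j$, or there are none if these coincide.

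The *value* of the schedule is $\sum_j\mu_j w_j$, where $w_j$ is the weight of the terminals whose claimed copies lie in $U_1\cup\dots\cup U_j$.

**Lemma 4.2.** *For constant $\omega$ and $\kappa$, one can compute in polynomial time, with $\mathcal R$ listed and the bounds given in unary, a search $\sigma$ of length at most $B_\kappa$ such that $\sum_j\mu_jW_\sigma(B_j)$ is at least the value of every schedule in every $(\mathcal R,\omega)$-layout, provided that a schedule exists. In the pathwise case, $\sigma$ ends at $x_\kappa$.*

*Proof.* Replacing each edge of a schedule by a shortest path preserves lengths, connectivity and parities. Nested spanning trees, or consecutive Euler trails, then give a search that reaches all locations of $U_1\cup\dots\cup U_j$ by time $B_j$. No terminal is claimed twice, so this search achieves at least the value of the schedule. It therefore suffices to find a best schedule.

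We use the standard dynamic program on tree decompositions, except that bags and regions are guessed along with the solution. Assign each edge to a node whose bag contains its ends. We may assume that, at each node, each $E_j$ has at most two edges between any pair of vertices, since deleting two of three parallel edges preserves connectivity and parity.

A *state* records a region and the list of locations in a bag. For each $j$, it also records:

- which bag vertices belong to $U_j$;
- how they are connected by the edges of $U_j$ in the subtree;
- the parities of their degrees in $E_j$ within the subtree;
- the length of $E_j$ within the subtree.

There are polynomially many states. For each, we maximize the value of the claims in the subtree.

A transition chooses at most two child states whose regions are disjoint subsets of the current region. It identifies some of their bag vertices with equally located vertices of the current bag, consistently with membership in each $U_j$. It also chooses the edges at the current node and, at a leaf, possibly a claim.

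Every component recorded by a child must contain an identified vertex. In the pathwise case, every child vertex that is not identified must have even degrees. The remaining entries of the state are then determined. At the root, we check the bounds, connectivity and parities. Accepted derivations correspond to schedules in layouts, and conversely.

If a state repeats along a root-to-leaf path, all branches between the two occurrences have empty regions and contribute no value. That part of the derivation can be removed. Hence it suffices to update the table as many times as there are states. With each entry, we store the corresponding edge multisets in the subdivision. ∎

*Proof of Theorem 4.1.* Let $\sigma^*$ be optimal. Cut it into $\kappa$ *stages* so that the first $j$ stages form its longest prefix of length at most $t_j$. In the pathwise case, we may assume that each stage uses each edge at most twice, without changing its ends or its vertex set. So there are at most $2\kappa|E|$ edge traversals in total.

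Take $\lambda$ and $\omega$ from Theorem 3.3 for $u=\kappa+1$ and $\eta=\varepsilon/(8\kappa)$. Put $\delta=\varepsilon t_\kappa/(8\kappa|E|)$. Delete all edges longer than $t_\kappa$ and keep the component of $r$. Replace each edge $e$ by a path of $(\lambda+1)(\lfloor\ell_e/\delta\rfloor+1)$ unit edges, and let one unit stand for length $\delta/(\lambda+1)$.

This subdivision has polynomial size. No edge becomes shorter, and $\sigma^*$ grows by at most $\varepsilon t_\kappa/4$.

Let $F$ be the multigraph formed by the stages. Let $P$ consist of $r$ and, in the pathwise case, the ends of the stages. With probability at least $1/2$, Theorem 3.3 gives a layout whose connectors stand for total length at most $2\eta t_\kappa$. It contains the following schedule.

- In the expanding case, let $U_j$ be the component of $r$ in the graph formed by the connectors and the copies of the first $j$ stages. Let $E_j$ consist of the edges of $U_j$ that are not in $U_{j-1}$, where $U_0$ has no edges.
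- In the pathwise case, follow the copy of stage $j$. Use connectors to move between principal copies and to visit claimed copies. Then delete pairs of repeated connectors until each occurs once or twice, and let $E_j$ be the result.

In both cases, $U_1\cup\dots\cup U_j$ contains the claimed copies of all terminals in the first $j$ stages. The connectors add at most $4\kappa\eta t_\kappa=\varepsilon t_\kappa/2$. Thus the schedule meets the bounds $t_j+\varepsilon t_\kappa$, converted to units and rounded down.

Apply Lemma 4.2 to all choices of $x_1,\dots,x_\kappa$ that respect the prescribed end, and keep the best result. Discarding partly traversed edges turns it into a search in the original graph without increasing any latency. If no schedule exists, return the empty search or a shortest path to the prescribed end. ∎

Repeating the algorithm and keeping the best search makes the failure probability exponentially small.

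## 5 The Latency Case

In this section, we prove our main result.

**Theorem 5.1.** *For fixed $h$ and $\varepsilon>0$, there are randomized polynomial-time $(1+\varepsilon)$-approximation algorithms for the expanding search problem and the pathwise search problem on $K_h$-minor-free graphs with arbitrary lengths and weights.*

*Proof.* Let $\varepsilon\le1$ be rational. Vertices at distance zero from $r$ can be visited first at no cost, so we may set their weights to zero. Then the optimum satisfies $\mathrm{OPT}\ge w(V)$.

Put $\kappa=\lceil1/\varepsilon^2\rceil$ and $t_j=\varepsilon(1+\varepsilon)^j$ for $j\in\mathbb Z$. For an offset $a\in\{0,\dots,\kappa-1\}$ and $b=a,a+\kappa,\dots$, let *block $b$* consist of the indices $b-\kappa<j\le b$. Stop after the first block in which all deadlines exceed $|V|\sum_e\ell_e$. Some optimal search $\sigma^*$ is complete by that time, and there are polynomially many blocks.

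For $j$ in block $b$, define
$$T_j=8t_{b-\kappa}+(1+\varepsilon)t_j,\qquad \mu_j=T_{j+1}-T_j,$$
where $T_{b+1}$ is given by the formula for the next block. Apply Theorem 4.1 to each block with these coefficients and with accuracy $\varepsilon(1+\varepsilon)^{-\kappa}$. After repetition, all calls succeed with high probability.

Let $\sigma_b$ be the search found for block $b$, and put
$$\bar w_j=w(V)-W_{\sigma_b}\bigl((1+\varepsilon)t_j\bigr),\qquad \bar w_j^*=w(V)-W_{\sigma^*}(t_j).$$
Within each block, $\sum_j\mu_j\bar w_j\le\sum_j\mu_j\bar w_j^*$. In particular, the search for the last block reaches all vertices of positive weight.

Let $\sigma$ be the concatenation of the searches $\sigma_b$. In the expanding case, skip edges that lead to no new vertex. In the pathwise case, return to $r$ after each block. Block $b$ takes time at most $4t_b$. Since $(1+\varepsilon)^\kappa\ge2$, it starts by time $8t_{b-\kappa}$. Hence at most weight $\bar w_j$ is unreached at time $T_j$.

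The first value $T_j$ is at most $10\varepsilon$. Moreover, $\mu_j=(1+\varepsilon)\varepsilon t_j$, except for an additional term of at most $8t_b$ when $j=b$. Therefore
$$L(\sigma)\le10\varepsilon\,w(V)+(1+\varepsilon)\sum_j\varepsilon t_j\bar w_j^*+8\sum_bt_b\bar w_b^* .$$
Summing over all integers $j$, we have
$$\sum_j\varepsilon t_j\bar w_j^*=(1+\varepsilon)\sum_j(t_j-t_{j-1})\bar w_j^*\le(1+\varepsilon)\mathrm{OPT}.$$
Consequently, some offset satisfies $\sum_bt_b\bar w_b^*\le2\,\mathrm{OPT}/(\varepsilon\kappa)\le2\varepsilon\,\mathrm{OPT}$. For this offset, $L(\sigma)\le(1+29\varepsilon)\mathrm{OPT}$. Trying all offsets and rescaling $\varepsilon$ completes the proof. ∎

## 6 The Quota and Budget Cases

The *quota tree* problem asks for a shortest tree that contains $r$ and has vertex weight at least a given quota. The *quota stroll* problem asks for a shortest walk from $r$ to a given vertex that visits at least this weight. With unit weights, these are $k$-MST and $k$-stroll. The case of a closed walk is $k$-TSP.

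**Theorem 6.1.** *For fixed $h$ and $\varepsilon>0$, there are randomized polynomial-time $(1+\varepsilon)$-approximation algorithms for quota tree and quota stroll on $K_h$-minor-free graphs. In particular, this holds for $k$-MST, $k$-TSP and $k$-stroll.*

*Proof.* An optimum of length zero is easy to detect. Otherwise, apply Theorem 4.1 with $\kappa=\mu_1=1$, letting $t_1$ range over the powers of $1+\varepsilon$ from $1$ to the first one exceeding $2\sum_e\ell_e$. Skip values smaller than the distance to a prescribed end.

For the smallest such $t_1\ge\mathrm{OPT}$, the search meets the quota with high probability and has length at most $(1+\varepsilon)^2\mathrm{OPT}$. Return the shortest search that meets the quota, and rescale $\varepsilon$. For the unrooted versions, try all roots. ∎

The *orienteering* problem asks for a walk between two given vertices that has length at most a budget $B$ and visits as much weight as possible. Here we use that Theorem 3.3 charges only the excess.

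**Theorem 6.2.** *For fixed $h$ and $\varepsilon>0$, there is a randomized polynomial-time $(1-\varepsilon)$-approximation algorithm for orienteering on $K_h$-minor-free graphs whose lengths are positive integers given in unary. The walk it returns has length at most $B$.*

*Proof.* We may assume that $B\le2\sum_e\ell_e$. Put $u=\max\{2,\lceil1/\varepsilon\rceil\}$ and $\eta=1/(2u)$. Replace each edge $e$ by $(\lambda+1)\ell_e$ unit edges and scale $B$ accordingly. No rounding is involved.

Let an optimal walk collect weight $W^*$, counting each vertex at its first visit. Cut it at terminals into $u$ possibly trivial subwalks, each of which collects at most $W^*/u$ strictly between its ends. Among these subwalks, let $\xi$ be the largest difference between the length of a subwalk and the distance between its ends.

Replace a subwalk that attains $\xi$ by a shortest path, and let $F$ be the multigraph of the resulting walk. It visits weight at least $(1-1/u)W^*$, and
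$$|F|\le B-\xi,\qquad \operatorname{ex}_u(F)\le u\xi.$$

Apply Theorem 3.3 with the two ends of the walk as portals. The connectors have total length at most $\xi/2$. As in the proof of Theorem 4.1, using each of them at most twice gives a pathwise schedule that visits all claimed copies and has length at most $B$. Lemma 4.2 with $\kappa=1$ therefore finds a walk of length at most $B$ and weight at least $(1-\varepsilon)W^*$, with probability at least $1/2$. ∎
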